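\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\def\PP{\mathbb P}\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\NN{\mathbb N}
\def\Mor{\mathrm{Mor}}\def\Tr{\operatorname{Tr}}\def\df{\operatorname{def}}\def\Br{\mathrm{Br}}\def\ev{\mathrm{ev}}
\def\cB{\mathcal B}\def\cG{\mathcal G}\def\cS{\mathcal S}\def\cP{\mathcal P}\def\cY{\mathcal Y}

\begin{document}

\title{Geometric Manin's Conjecture for polarized uniruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective uniruled complex variety with a big and nef divisor $L$. Lehmann and Tanimoto showed that, outside a proper closed subset, the families of rational curves orthogonal to the adjoint divisor have the expected dimension. We count these families. We prove Geometric Manin's Conjecture for every pair $(X,L)$, with a corrected exceptional set and leading constant, and show by example that a correction is needed. We also find the exact order of growth when no dominant family is discarded.
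\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective uniruled variety of dimension $n$ over $\CC$ and let $L$ be a big and nef $\QQ$-divisor. Let $a=a(X,L)$ be the least number such that $K_X+aL$ is pseudo-effective. Let $F(X,L)$ be the cone of nef curve classes orthogonal to $K_X+aL$, and let $b=b(X,L)$ be its dimension. Lehmann and Tanimoto \cite{LT19} proposed that $a$ governs the dimensions of the components of $\Mor(\PP^1,X)$ and that $b$ governs their number.

Their main theorem settles the dimensions. The subvarieties $Y$ with $a(Y,L)>a$ fill a proper closed subset $V\subset X$. Let $\cS$ be the set of components of $\Mor(\PP^1,X)$ which have nonzero class in $F(X,L)$ and parametrize a curve not contained in $V$. By \cite[Theorems 1.1 and 4.4]{LT19}, every $M\in\cS$ is a dominant family of dimension $aL\cdot M+n$. In this paper we count the elements of $\cS$, with no hypothesis on $-K_X$ or on the Iitaka dimension of $K_X+aL$.

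\subsection{The counting function}

For a set $\mathcal T$ of components put
\[
N_{\mathcal T}(q,d)=\sum_{M\in\mathcal T,\ L\cdot M\le d}q^{\dim M}.
\]
For the set of Manin components, \cite[Theorems 1.6 and 6.11]{LT19} give the bound $O(q^{(a+\epsilon)d})$ when $q$ is large, and Geometric Manin's Conjecture \cite[Conjecture 6.6]{LT19} predicts an asymptotic of order $q^{ad}d^{b-1}$.

Call $M\in\cS$ \emph{primitive} if the evaluation map $M\times\PP^1\to X$ has irreducible general fibers, or equivalently if it factors rationally through no thin morphism. Let $\cP$ be the set of primitive components.

\begin{theo}\label{main}
Let $X$ be a smooth projective uniruled variety and let $L$ be a big and nef $\QQ$-divisor.
\begin{enumerate}
\item The number of primitive components of class $\alpha$ is bounded independently of $\alpha\in F(X,L)$.
\item There are a finitely generated abelian group $\Lambda$ of rank $b$ and a homomorphism $\Lambda\to N_1(X)_\ZZ$, $\lambda\mapsto[\lambda]$, with finite kernel, such that for every $q>1$
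\[
N_\cP(q,d)\ \sim\sum_{\substack{\lambda\in\Lambda,\ [\lambda]\in F(X,L)\\ L\cdot[\lambda]\le d}}q^{aL\cdot[\lambda]+n}\ \asymp\ q^{ad}d^{b-1}.
\]
\item Suppose that $\kappa(K_X+aL)=0$, and let $E$ be the support of the effective divisor $\QQ$-linearly equivalent to $K_X+aL$. Then
\[
\Lambda=\pi_2(X\setminus E)^{\pi_1(X\setminus E)},
\]
and the counting function of the Manin components of \cite[Definition 6.2]{LT19} is also $\asymp q^{ad}d^{b-1}$.
\end{enumerate}
\end{theo}

\begin{coro}\label{fano}
Let $X$ be a smooth weak Fano variety and let $L=-K_X$. With $r=r(X,L)$ and $\alpha(X,L)$ as in \cite[Definition 6.1]{LT19}, as the integer $d$ tends to infinity we have
\[
N_\cP(q,dr)\sim|\Br(X)|\,\frac{q^{n}\alpha(X,L)}{1-q^{-r}}\,q^{dr}d^{\rho(X)-1}.
\]
\end{coro}

This is the formula conjectured in \cite{LT19}, with the Brauer factor of later formulations (see \cite{Tan21}). Example \ref{example} shows that it fails, with or without this factor, if one counts all the Manin components of \cite{LT19} instead of the primitive ones.

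\subsection{Number of components}

Without discarding any dominant family the growth can be faster. An \emph{$a$-cover} is a generically finite surjection $f:Y\to X$ from a smooth projective variety with $a(Y,f^*L)=a$; we allow the identity. Let $B$ be the supremum of $b(Y,f^*L)$ over all $a$-covers. For $\alpha\in F(X,L)$ let $e(\alpha)$ be the supremum of the dimensions of the polytopes $F(Y,f^*L)\cap f_*^{-1}(\alpha)$.

\begin{theo}\label{all}
Let $X$ and $L$ be as in Theorem \ref{main}. Then $B$ is finite and the following hold.
\begin{enumerate}
\item There is a constant $C$ such that at most $C^{k+1}d^{B-1}$ dominant components $M$ satisfy $L\cdot M=d$ and $(K_X+aL)\cdot M=k$.
\item For large $q$, the counting function of all dominant components, of arbitrary class, is $\asymp q^{ad}d^{B-1}$.
\item For a nonzero integral class $\alpha\in F(X,L)$, the number of dominant components of class $m\alpha$ is $O(m^{e(\alpha)})$. It is $\asymp m^{e(\alpha)}$ for sufficiently divisible $m$.
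\item The series $\sum_{M\in\cS}t^{[M]}$ and $\sum_{M\in\cP}t^{[M]}$ are rational functions.
\end{enumerate}
\end{theo}

For a weak Fano variety with $L=-K_X$ we always have $k=0$. Then (1) is Batyrev's conjecture with the optimal exponent, without the hypothesis on chains in \cite[Theorem 1.4]{LT19}. Part (3) proves and sharpens \cite[Conjecture 5.4]{LT19}.

The main tool is a breaking theorem which holds on a neighborhood of the face $F(X,L)$.

\begin{theo}\label{break}
There is an $\epsilon>0$ depending only on $n$ with the following property. Every dominant component $M$ with $-K_X\cdot M\ge(1-\epsilon)aL\cdot M$, and of sufficiently large degree in terms of $(X,L)$, degenerates as a family of stable maps to a union of two free curves.
\end{theo}

\subsection{Earlier work}

Geometric Manin's Conjecture has been checked for several classes of Fano varieties (see \cite[Section 6]{LT19} and \cite{Tan21}), notably for Fano threefolds \cite{BLRT,BJ}. For Fano varieties with $L=-K_X$, Theorem \ref{break} is the Movable Bend-and-Break conjecture \cite[Conjecture 4.9]{Tan21}, proved in dimension three in \cite{BLRT}, where it is used to study a monoid of components. Jovinelly, Lehmann and Riedl \cite{JLR} found very free curves on all interior rational rays of the nef cone of curves of a Fano variety. We rely on the recent theorem of Xu \cite{Xu} on free curves in singular Fano varieties; it is the only unpublished result that we use.

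Recently one-cycles modulo algebraic equivalence on a projective rationally connected variety were identified with $H_2$ \cite{HW} (see also \cite{TX}), and a stable form of the Cohen--Jones--Segal conjecture was proved \cite{Stab}. Proposition \ref{group} is a statement of this kind, which we need for open varieties and for stabilization by a prescribed family. Stable results by themselves do not bound the number of components in a given degree. Related approximation theorems are in \cite{Gou,DGX}. Our gluing uses holomorphic sprays in the manner of Forstneri\v c \cite{For}, together with the substitution $w=z^p$ familiar from Poletsky's theory of discs \cite{Pol}.

\section{Preliminaries}

The number $a$ is rational by \cite{BCHM}, and we rescale $L$ so that $a=1$. We write $F=F(X,L)$, and we also write $L$ for its pullbacks. The \emph{defect} of a nef class $\beta$ is $\df(\beta)=(K_X+L)\cdot\beta\ge0$. A free curve has $L$-degree at least $2$. Embed $X\subset\PP^\nu$ by a divisor $H$ with $H-L$ ample, and let $\widehat X$ be the affine cone. Since $L$ is big, $H\cdot\beta=O(L\cdot\beta)$ on nef classes. The notation $f\asymp g$ means $f=O(g)$ and $g=O(f)$.

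Fix a countable algebraically closed field of definition $k_0\subset\CC$. A complex point of a $k_0$-variety is \emph{generic} if it lies in no proper $k_0$-subvariety. We use the standard properties of free curves from \cite[II.3 and II.7]{Kol}. In particular, a rational curve through a generic point is free, a general free curve avoids a given subset of codimension two, and trees of free curves are unobstructed.

\subsection{Based components}

Fix a generic point $x\in X$ and a lift $\hat x\in\widehat X\setminus0$. The space of morphisms $f:\PP^1\to X$ with $f(0)=x$ is smooth. Let $\Gamma$ be its set of components. Gluing at $x$ and smoothing makes $\Gamma$ a commutative monoid. Let $\Gamma_F$ be the submonoid of defect zero.

The group $\cG=\mathrm{Aut}(\CC/k_0(x))$ acts on $\Gamma$, preserving sums and numerical classes. Its nonzero orbits correspond to the dominant components of $\Mor(\PP^1,X)$. Thus $\cS=(\Gamma_F\setminus0)/\cG$, and $\cP$ is the set of nonzero invariant elements of $\Gamma_F$.

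Suppose that $\theta\in\Gamma$ is invariant. Attaching a free member of the corresponding dominant component at \emph{any} point of a curve in $\gamma$ and smoothing yields $\gamma+\theta$. Indeed, the space of such attachments is smooth over $\PP^1$ with connected general fiber, so it is connected.

A based morphism of $H$-degree $h$ is a polynomial map $f:\mathbb A^1\to\widehat X$ of degree $h$ with $f(0)=\hat x$. The polynomial maps of degree at most $h$ with $f(0)=\hat x$ are cut out in $\CC^{(\nu+1)h}$ by equations of bounded degree. By B\'ezout's inequality,
\begin{equation}\label{bezout}
\text{the degrees of the components of this scheme sum to at most }e^{O(h)}.
\end{equation}

\subsection{Existence of free curves}

\begin{lemm}\label{mmp}
There is a rational number $\epsilon_0\in(0,1)$, depending only on $n$, such that the following hold for every smooth projective $Y$ of dimension at most $n$.
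\begin{enumerate}
\item If $(Y,\Delta)$ is klt and $K_Y+\Delta$ is not pseudo-effective, then $K_Y+\Delta$ is negative on some free rational curve.
\item Let $L$ be a big and nef $\QQ$-divisor on $Y$ with $K_Y+L$ pseudo-effective, and let $D$ be a reduced snc divisor. If $K_Y+\frac12D+(1-\epsilon_0)L$ is not pseudo-effective, then some free rational curve is disjoint from $D$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) By \cite[Corollary 1.3.3]{BCHM} a $(K_Y+\Delta)$-MMP ends with a Mori fiber space $Y'$. A very general fiber $Z$ is a klt Fano variety. By \cite[Theorem 1.1]{Xu}, every klt Fano variety has a free rational curve in its smooth locus. A general such curve in $Z$ avoids the locus of codimension at least two where $Y'\dashrightarrow Y$ is not an open immersion. Its transform is the required curve.

(2) Choose $\Delta\sim_\QQ\frac12D+(1-\epsilon_0)L$ with $(Y,\Delta)$ $\frac13$-lc, and argue as in (1). Then $Z$ is $\frac13$-lc. Such Fano varieties are bounded \cite{Bir}, so $Z$ has a projective embedding in which $\kappa=\deg(-K_Z)$ is at most an integer $\kappa_0(n)$. Let $L_Z$ and $D_Z$ be the restrictions to $Z$ of the pushforwards of $L$ and $D$. We have $\deg L_Z\ge\kappa$ and $\frac12\deg D_Z+(1-\epsilon_0)\deg L_Z<\kappa$. With $\epsilon_0=1/(2\kappa_0)$ this gives $\deg D_Z<1$. So $D_Z=0$, and the curve misses $D$.
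\end{proof}

\section{Gluing along circles}

Cut $\PP^1$ along finitely many disjoint circles into closed pieces $\Omega_i$. In a \emph{gluing problem} the unknowns are maps $t_i$ from $\Omega_i$ to given complex manifolds, of H\"older class $C^{1/2}$ and holomorphic in the interior. Such maps form complex Banach manifolds \cite[Theorem 1.1]{For}. On the circle between $\Omega_i$ and $\Omega_j$ we impose an equation
\[
e(t_i(z),z)=e'(t_j(z),z),
\]
where $e,e'$ are holomorphic maps to a common manifold. If this manifold is fibered and both sides automatically lie in the same fiber, we linearize along the fibers. A solution is \emph{regular} if the linearized operator has a bounded right inverse.

Suppose that the equations depend holomorphically on a parameter $\omega$ in a Banach space. The implicit function theorem gives:

\begin{lemm}\label{ift}
Near a regular solution for $\omega=0$, the space of pairs $(\omega,\text{solution})$ is the product of a ball of parameters and a ball. Consequently, given a compact path of regular solutions for $\omega=0$, for all small $\omega$ there is a connected complex Banach manifold of solutions which contains all solutions close to the path.
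\end{lemm}

A connected complex manifold mapping holomorphically to a scheme maps into one irreducible component. We check regularity with two classical facts. First, the Cauchy integral solves the \emph{Cousin problem} for a trivial bundle: it produces, boundedly, a piecewise holomorphic function with prescribed H\"older jumps and vanishing at a prescribed point. Second, over a proper open subset of $\PP^1$ holomorphic vector bundles are trivial and their surjections split.

\begin{lemm}\label{approx}
Let $\pi:W\to U$ be a smooth morphism of smooth quasi-projective varieties. Let $f_\lambda$, $\lambda\in[0,1]$, be a continuous family of holomorphic maps from a neighborhood of $S^1$ to $U$, and let $t_\lambda:S^1\to W$ be a continuous family of lifts. Then $t_\lambda$ is uniformly approximated by a continuous family of lifts holomorphic on a fixed annulus. If $t_0$ or $t_1$ is already holomorphic, it can be left unchanged.
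\end{lemm}

\begin{proof}
Replacing $W$ by an affine-space bundle over it (Jouanolou's device), we may assume that $W$ is closed in some $\CC^k$. Let $\mathcal N\subset W\times\CC^k$ be a complement to $T_{W/U}$. The map $\mathcal N\to\CC^k\times U$, $(t,v)\mapsto(t+v,\pi(t))$, is an open embedding near any compact part of the zero section. Inverting it gives a holomorphic map $\varrho$ to $W$ with $\pi\varrho(y,u)=u$ and $\varrho(t,\pi(t))=t$. Take $\varrho(y_\lambda,f_\lambda)$, where $y_\lambda$ is a Fej\'er mean of $t_\lambda$, interpolated linearly with $t_0$ or $t_1$ near the ends when these are holomorphic.
\end{proof}

\section{Breaking free curves}

In this section we prove Theorem \ref{break}. We first degenerate $M$ to a high multiple of a curve of bounded degree, and then deform this multiple until a bubble forms at a generic point of $X$.

Let $M$ be a dominant component and set $\ell=L\cdot M$, $d=-K_X\cdot M$, $h=H\cdot M$. Let $\widehat M\subset\CC[z]_{\le h}^{\nu+1}$ be the closure of the cone over $M$. A nonzero $f\in\widehat M$ is the product of a scalar polynomial and a morphism, which we call the \emph{reduction} of $f$. Let $\cB(M)$ be the set of these reductions. It is Zariski closed in each degree, and it contains the reduction of any limit of its members.

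Let $f_t$ be an algebraic family of nonzero elements of $\widehat M$ and let $t_0$ be general. Then for $(t,s)$ near $(t_0,0)$ there is a holomorphic family
\begin{equation}\label{approach}
f_{t,s}\in\widehat M,\qquad f_{t,0}=f_t,\qquad f_{t,s}\text{ a free member of $M$ for }s\ne0.
\end{equation}
To see this, take a log resolution of $\widehat M\times\mathbb A^1$ with a divisor dominating $\{f_t\}\times0$, and use coordinates at a general point of that divisor.

\subsection{Deformations inside the boundary}

\begin{lemm}\label{prop}
Let $g_t$, $t\in P$, be a dominant algebraic family in $\cB(M)$ and let $t_0\in P$ be general. Let $G_j\to g_{t_0}$ be a sequence of morphisms. Suppose that each point of $\PP^1$ has a neighborhood on which $G_j(z)=g_{t_j(z)}(z)$ for holomorphic maps $t_j$ converging to $t_0$. Then $G_j\in\cB(M)$ for large $j$.
\end{lemm}

The hypothesis is automatic at points $z$ where $t\mapsto g_t(z)$ is submersive at $t_0$.

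\begin{proof}
After a generically finite base change, write $g_t$ as the reduction of $f_t\in\widehat M$, and choose $f_{t,s}$ as in \eqref{approach}. Take small discs around the base points of $f_{t_0}$ and the finitely many non-submersive points. The unknowns of our gluing problem are maps $t$ from the discs to $P$ and a map $G$ from the complement to $X$. The equations are $G(z)=f_{t(z),s}(z)$.

For $s=0$ the solution $(t_0,g_{t_0})$ is regular: lift the jumps to $T_{t_0}P$ and solve the Cousin problem for this trivial bundle. For small $s\ne0$ the nearby solutions form a connected manifold of morphisms containing the free curve $f_{t_0,s}$, so they lie in $M$. For large $j$, the map $G_j$ is a nearby solution for $s=0$. It is therefore a limit of members of $M$ outside the discs.
\end{proof}

\begin{lemm}\label{node}
Suppose that $f\in\widehat M\setminus0$ vanishes at $0$, and that its reduction is nonconstant and takes a generic value at $0$. Then $M$ degenerates to a union of two free curves.
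\end{lemm}

\begin{proof}
Let $e$ be the order of vanishing, so that $0<e<h$. The elements of $\widehat M$ of order $e$ at $0$ dominate $X$ through the value of their reduction at $0$. Apply \eqref{approach} and restrict $t$ to a slice which this map identifies with a small coordinate ball in $X$, disjoint from some hyperplane. Put $\phi_t(z)=f_{t,s}(\rho z)$, choosing first $\rho$ and then $s\neq0$ small. Then $\phi_t\in M$, and $\phi_t(z)$ is as close to $t$ as we wish for $\frac12\le|z|\le2$. Exactly $e$ intersections with the hyperplane lie in $|z|<1$.

Cut $\PP^1$ along $|z|=1$. The equation $t_0(z)=t_\infty(z)$ has only constant solutions, and they are regular. So the solutions of any small perturbation are parametrized by their value at $0$, or at $\infty$. Gluing $\phi_t$ inside to the constant maps $t$ outside gives curves $A_t$ of $H$-degree $e$ with $A_t(\infty)=t$. Gluing the constants inside to $\phi_t$ outside gives curves $B_t$ of $H$-degree $h-e$ with $B_t(0)=t$. Both families are free.

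Now glue $A_t(z/\lambda)$ inside to $B_t(z)$ outside. This is a small perturbation uniformly for $0\le\lambda\le1$. For $\lambda=1$ the resulting curve also solves the problem of gluing $\phi_t$ to $\phi_t$, so it is one of the $\phi_t$. For $0<\lambda\le1$ the curves are free, since their value at $\infty$ moves submersively. As $\lambda\to0$ they converge to the union of an $A_{t}$ and a $B_{t'}$.
\end{proof}

\subsection{Multiple covers in the boundary}

\begin{prop}\label{cover}
Fix $0<\epsilon<\frac14$ and $K_0\ge1$. There is a constant $K_1$ such that if $d\ge(1-\epsilon)\ell$ and $\ell$ is large, then there are an integer $r$ with $K_0\le\ell/r\le K_1$ and a $k_0$-subvariety $P\subset\Mor(\PP^1,X)$ with the following properties.
\begin{enumerate}
\item The map $\ev_0:P\to X$ is dominant, $L\cdot P\le\ell/r$, and $\dim P-n\ge(1-4\epsilon)\ell/r$.
\item We have $g\circ\varphi\in\cB(M)$ for all $g\in P$ and all polynomials $\varphi$ of degree at most $r$.
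\end{enumerate}
\end{prop}

\begin{proof}
Let $Z\subset\widehat M$ be the closure of a based component of $M$, normalized by $f(0)=\hat x$. It has dimension $d$, and it is a weighted cone in which the coefficients of $z^k$ have weight $k$. Let $Z_r\subset Z$ be the locus of polynomials in $z^r$ and put $D_r=\dim Z_r$. Let $\mu$ be the value at $s=1$ of $(1-s)^d$ times the Hilbert series of $Z$. We estimate this positive rational number in two ways.

\emph{Step 1: an upper bound for $\mu$.} Pass to the initial ideal for a monomial order refining the ordinary degree. This preserves both the weighted Hilbert series and the ordinary degree of $Z$. Each $d$-dimensional coordinate subspace contributes its multiplicity divided by the product of its weights, and that product is at least $d!/(\nu+1)^d$. By \eqref{bezout}, and since $h=O(d)$, we get $\log\mu\le-d\log d+O(d)$.

\emph{Step 2: the denominator of $\mu$.} Fix a prime $p$ and let $m$ be the prime-to-$p$ part of $h!$. For $i=0,1,\dots$ choose $D_{p^i}-D_{p^{i+1}}$ general linear combinations of those powers of coordinates which have weight $p^im$. These powers have common zero locus $Z_{p^{i+1}}$. By induction, the forms chosen up to stage $i$ cut $Z$ down to dimension at most $D_{p^{i+1}}$. So all together they form a homogeneous system of parameters. The product of their weights with $\mu$ is an integer, whence $v_p(\mu)\ge-\sum_{i\ge1}D_{p^i}$. Combining this with Step 1,
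\begin{equation}\label{mangoldt}
\sum_{r=p^i\le h}D_r\log p\ \ge\ d\log d-O(d).
\end{equation}

\emph{Step 3: $rD_r\le d$.} Let $\Theta$ be a component of the locus of polynomials in $w=z^r$ in $\widehat M$ which contains a component of $Z_r$ of dimension $D_r$. As $x$ is generic, $\Theta$ dominates $\widehat X$ and $\dim\Theta\ge D_r+n+1$. A general tangent space of $\Theta$ therefore generates a sheaf on the $w$-line of rank $n+1$ and degree at least $D_r$. Hence the ratio of two general $(n+1)$-fold wedges of tangent vectors is a rational function of degree at least $rD_r$ in $z$. At a member $f$ of $M$, on the other hand, tangent vectors to $\widehat M$ are sections of an extension of $f^*T_X$ by $\mathcal O$, so such ratios have degree at most $d$. This bound passes to the limit in \eqref{approach}.

\emph{Step 4: the choice of $r$.} Mertens' estimate $\sum_{p^i\le y}(\log p)/p^i=\log y+O(1)$ and \eqref{mangoldt} give
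\[
\sum_{r=p^i\le h}(d/r-D_r)\log p=O(d).
\]
All terms are nonnegative by Step 3. If $D_r<(1-\epsilon)d/r$ throughout the range $K_0\le\ell/r\le K_1$, then the sum is at least $\epsilon d(\log(K_1/K_0)-O(1))$. For $K_1$ large this is impossible. So some $r$ in this range has $D_r\ge(1-2\epsilon)K$, where $K=\ell/r$.

\emph{Step 5: base points.} Write the general element of a largest component of $Z_r$ as $\chi(z^r)g(z^r)$, with $g$ a morphism and $\chi(0)=1$. Suppose that the maps $g$ form a family $P_x$ of dimension $D_r-k$. For fixed general $g$, the polynomial $\chi$ then moves in a $k$-dimensional family. Only countably many $w$ have non-generic image $g(w)$, so some $\chi$ has $k$ distinct roots with generic image.

Take a stable limit of graphs of members of $M$ converging to this element. Besides the graph of $g(z^r)$, it contains a nonconstant tree through a generic point over each of $rk$ points. Each tree contains a free curve. Since $L$ is nef, $L\cdot g+2k\le K$. Also $D_r-k\le-K_X\cdot g\le L\cdot g$. Hence $k\le K-D_r\le2\epsilon K$ and $\dim P_x\ge(1-4\epsilon)K$. Let $P$ be a component of $\{g:g(z^r)\in\cB(M)\}$ containing $P_x$. It is defined over $k_0$, so it satisfies (1).

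\emph{Step 6: proof of (2).} The family $P$ is stable under $g(w)\mapsto g(\lambda w)$. Let $g\in P$ be general and let $\varphi$ of degree $r$ be close to $z^r$. Away from $0$ we have $g(\varphi(z))=g(\lambda(z)z^r)$, with $\lambda=\varphi/z^r$ holomorphic and close to $1$. At $0$ evaluation is submersive. Lemma \ref{prop} gives $g\circ\varphi\in\cB(M)$, and (2) follows by taking closures.
\end{proof}

\subsection{Bubbles in multiple covers}

For a morphism $g$ and an effective divisor $\Sigma$ on $\PP^1$, let $\Mor(g,\Sigma)$ be the scheme of morphisms agreeing with $g$ on $\Sigma$. For $p\ge1$ let $\mathcal A_p(g,\Sigma)\subset X\times\mathbb A^1$ be the set of pairs $(y,c)$ with the following property. For $\varphi=z^p+c$, some component of $\Mor(g\circ\varphi,\varphi^*\Sigma)$ through $g\circ\varphi$ has a nonzero limit polynomial which vanishes at $0$, and whose reduction is nonconstant and takes the value $y$ at $0$.

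\begin{prop}\label{bubble}
Suppose that $g(0)=x$ and that
\begin{equation}\label{hyp}
-K_X\cdot g-n(\deg\Sigma+1)>(1-\epsilon_0)L\cdot g.
\end{equation}
Then for some $p$ the Zariski closure of $\mathcal A_p(g,\Sigma)$ contains the graph of $g|_{\mathbb A^1}$.
\end{prop}

\begin{proof}
Let $P$ be a smooth dense open subset of a component of $\Mor(g,\Sigma)$ through $g$, with members $g_t(w)$. We have $\dim P\ge-K_X\cdot g+n-n\deg\Sigma$.

\emph{Step 1: behavior at infinity.} Let $\mathcal K$ be the function field of the image of $P\times\PP^1\to X\times\PP^1$. It has transcendence degree $m+1$ with $m\le n$. The valuation of $P\times\infty$ restricts to a divisorial valuation of $\mathcal K$. So there is $y=(y_1,\dots,y_m)$ in $\mathcal K$, regular at the generic point of $P\times\infty$, whose entries have algebraically independent restrictions. After shrinking $P$, the map $y(\cdot,\infty)$ factors as $P\to T\to\CC^m$, with the first map smooth with irreducible fibers and the second \'etale.

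Since $\mathcal K$ is algebraic over $\CC(y,w)$, the point $g_t(w)$ is locally a holomorphic function of $(y(t,w),1/w)$ near $P\times\infty$. The germ of this function is locally constant, hence constant, along a fiber $W$ of $P\to T$. Thus for $t,t'$ near a compact subset of $W$ and $w$ near $\infty$,
\begin{equation}\label{match}
y(t,w)=y(t',w)\quad\Longrightarrow\quad g_t(w)=g_{t'}(w).
\end{equation}

\emph{Step 2: a complete curve.} Let $\Phi:P\times\PP^1\dashrightarrow\cY$ be a smooth model, projective over $X\times T\times\PP^1$, of the Stein factorization of $P\times\PP^1\to X\times T\times\PP^1$. Let $\mathcal U\subset\cY$ be the image of the smooth locus of $\Phi$. After blowing up outside $\mathcal U$, which can only enlarge $\mathcal U$, we may assume that the divisorial part $\mathcal D$ of $\cY\setminus\mathcal U$ is snc. Fix a general $\tau\in T$, with fibers $W\subset P$ and $\cY_\tau\subset\cY$.

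A general $t\in W$ gives a section $s$ of $\cY_\tau\to\PP^1$. The space $T_tW$ injects into $H^0(s^*T_{\cY_\tau/\PP^1})$ and generates a subsheaf $\mathcal E$ of full rank. By \eqref{hyp},
\[
\deg\mathcal E\ge\dim W-n\ge\dim P-2n>(1-\epsilon_0)L\cdot g.
\]
Suppose that $s$ meets $\mathcal D$ at some point with multiplicity $j$. The colength of $\mathcal E$ there is positive, because $\Phi$ is not smooth there. It is also at least $j-1$, because a logarithmic top form on $\cY_\tau$ pulls back to a form with at most simple poles. So it is at least $j/2$. Summing over all points gives $(K_{\cY_\tau/\PP^1}+\frac12\mathcal D)\cdot s\le-\deg\mathcal E$. The sections $s$ dominate $\cY_\tau$, so
\[
K_{\cY_\tau/\PP^1}+\tfrac12\mathcal D+(1-\epsilon_0)L
\]
is not pseudo-effective.

For a klt pair over $\PP^1$, the direct images of sufficiently divisible multiples of the relative log canonical divisor are nef \cite[Theorem 4.13]{Cam}, so they have sections when they are nonzero. Applying this after adding a small ample divisor, we see that the displayed divisor is not pseudo-effective on the fiber $Y$ over a very general $c\in\mathbb A^1\setminus\Sigma$.

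The map $Y\to X$ is generically finite onto a subvariety not contained in $V$. So $L$ is big on $Y$ and $K_Y+L$ is pseudo-effective. Lemma \ref{mmp}(2) gives a free curve $A:\PP^1\to Y$, and we may take it to lie in $U=\mathcal U\cap Y$.

\emph{Step 3: lifting loops.} The map $\Phi(\cdot,c)$ is a smooth surjection from an open subset of $W$ to $U$. Over a dense Zariski open set it is a fiber bundle with connected fibers. We may assume that this set contains $A(\infty)$, so that it contains all but finitely many points of $A$.

Then $A|_\CC$ has a continuous lift $\sigma$. Indeed, use local sections on small discs around the exceptional points, extend along a tree of arcs joining these discs, and extend to $\CC$ by homotopy lifting. Using a trivialization near $A(\infty)$, we arrange that the loops $\sigma(\lambda z)$, $|z|=1$, converge as $\lambda\to\infty$. By Lemma \ref{approx} we obtain a continuous family of holomorphic maps $t_\lambda$, $\lambda\in[0,\infty]$, from a neighborhood of an annulus $\rho\le|z|\le1/\rho$ to $W$, such that $t_0$ is constant and
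\[
\Phi(t_\lambda(z),c)=A(\lambda z),
\]
with $\Phi$ smooth at these points.

\emph{Step 4: gluing.} Since $A$ is free, the space of maps from $\PP^1$ to fibers of $\cY\to T\times\PP^1$ is smooth over $T\times\PP^1$ at $A$. Write its germ as $A_{v,w}$, where $w$ is near $c$ and $v$ lies in a manifold $S$ which submerses to $T$. Put $\varphi=z^p+c$. We look for maps $v$ from $|z|\le\rho$ to $S$, $t$ from the annulus to $P$, and $t'$ from $|z|\ge1/\rho$ to $P$, with
\begin{align*}
A_{v(z),\varphi(z)}(\lambda z)&=\Phi(t(z),\varphi(z))&&\text{on }|z|=\rho,\\
y(t(z),\varphi(z))&=y(t'(z),\varphi(z))&&\text{on }|z|=1/\rho.
\end{align*}
The parameter $\omega=(\varphi-c,1/\varphi)$, restricted to the two circles respectively, tends to $0$ as $p\to\infty$. For $\omega=0$ we have a path of solutions indexed by $\lambda\in[0,\infty]$, with $v$ constant, $t=t_\lambda$ and $t'=t_0$.

These solutions are regular, even with $\lambda$ and $v(0)$ fixed. The components of the linearized equations along $T$ form the Cousin problem for a trivial bundle on $\PP^1$. What remains is an equation on $|z|=\rho$ in the bundle $A(\lambda z)^*T_Y$. Variations of $v$ and of $t$ over $\tau$ surject onto this bundle, on the inner disc and on the annulus respectively. So this is a Cousin problem on the disc $|z|\le1/\rho$.

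We treat $\lambda\in\PP^1$ as a further unknown and apply Lemma \ref{ift} for large $p$. By \eqref{match}, a solution with $\lambda\ne\infty$ defines a morphism $G:\PP^1\to X$, given on the three pieces by the image of $A_{v(z),\varphi(z)}(\lambda z)$, by $g_{t(z)}(\varphi(z))$, and by $g_{t'(z)}(\varphi(z))$. The divisor $\varphi^*\Sigma$ misses the inner disc, so $G\in\Mor(g\circ\varphi,\varphi^*\Sigma)$.

All these maps lie in one irreducible component. For $\lambda=0$ they include $g_t\circ\varphi$ for every $t\in P$ near $t_0$, so this component contains $g\circ\varphi$. As $\lambda\to\infty$, the curve $A_{v(0),c}$, which has positive $L$-degree, bubbles off at $z=0$. The remaining map has class $p[g]-[A]\ne0$, and its value at $0$ is the image of $A_{v(0),c}(\infty)$.

Finally we may vary $c$ and $v(0)$ slightly. So $\mathcal A_p(g,\Sigma)$ contains the image of a nonempty analytically open subset of $\cY$. Its Zariski closure then contains the image of $P\times\mathbb A^1$, and hence the graph of $g$.
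\end{proof}

\begin{proof}[Proof of Theorem \ref{break}]
Take $\epsilon=\epsilon_0/(24n)$ and $K_0>2n/\epsilon_0$, and let $K_1$ be as in Proposition \ref{cover}. The pairs $(g,\Sigma)$ with $g(0)=x$ and $L\cdot g\le K_1$ which satisfy \eqref{hyp} form a scheme of finite type. For each $p$ the conclusion of Proposition \ref{bubble} is a constructible condition on $(g,\Sigma)$. Over $\CC$, a countable constructible cover has a finite subcover. So we can always take $p\le p_0$ for some $p_0$ independent of $M$.

Let $\ell>p_0K_1$ be large, and take $r$, $P$ and $K=\ell/r$ from Proposition \ref{cover}. Then $r>p_0$. Choose a generic $g\in P$ with $g(0)=x$. Let $R$ be the divisor cut out by the maximal minors of $T_gP\otimes\mathcal O\to g^*T_X$. The image sheaf has degree at least $\dim P-n$. Hence $-K_X\cdot g\ge(1-4\epsilon)K$ and $\deg R\le4\epsilon K$. So $\Sigma=2R$ satisfies \eqref{hyp}. Let $p\le p_0$ be given by Proposition \ref{bubble} and put $\varphi=z^p+c$.

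We claim that any $G\in\Mor(g\circ\varphi,\varphi^*\Sigma)$ close to $g\circ\varphi$ is locally of the form $g_{t(z)}(\varphi(z))$ with $t(z)\in P$ close to $g$. Work in local coordinates, on an $n$-dimensional slice of $P$ centered at $g$ whose Jacobian matrix $J(w)$ has determinant $\delta(w)$ defining $R$. Then
\[
g_{\delta v}=g+\delta Jv+\delta^2Q(v)=g+\delta J\bigl(v+J^{\rm adj}Q(v)\bigr),
\]
where $Q$ vanishes to second order in $v$. After substituting $w=\varphi(z)$ we have $G=g+\delta^2\xi$ with $\xi$ small. The implicit function theorem solves $v+J^{\rm adj}Q(v)=J^{\rm adj}\xi$, proving the claim.

The family $g_t(z^p+c)$ over $P\times\mathbb A^1$ lies in $\cB(M)$, and $(g,c)$ is general in it for all but finitely many $c$. For these $c$, Lemma \ref{prop} shows that $\cB(M)$ contains a neighborhood of $g\circ\varphi$ in $\Mor(g\circ\varphi,\varphi^*\Sigma)$. It therefore contains every component through that point. The constructible set $\mathcal A_p(g,\Sigma)$ has the graph of $g$ in its closure, so it contains a pair $(y,c)$ with such a $c$ and with $y$ generic. A polynomial multiple of the corresponding limit lies in $\widehat M$, and Lemma \ref{node} applies.
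\end{proof}

\begin{coro}\label{fg}
\begin{enumerate}
\item The monoid $\Gamma_F$ is finitely generated. There is a constant $C$ such that every $\gamma\in\Gamma$ lies in $\gamma_0+\Gamma_F$ for some $\gamma_0$ with $L\cdot\gamma_0\le C\df(\gamma)$.
\item If a $\QQ$-divisor $D$ is nonnegative on $\Gamma_F$, then $K_X+L+\eta D$ is $\QQ$-linearly equivalent to an effective divisor for small rational $\eta>0$. In particular the classes of $\Gamma_F$ generate the cone $F$.
\end{enumerate}
\end{coro}

\begin{proof}
(1) In a union of two free curves the node can be moved to $x$. Since $\cG$ permutes the based components of $M$ transitively, each of them is decomposable whenever $M$ degenerates to such a union. By Theorem \ref{break}, an indecomposable $\gamma$ either has bounded degree or satisfies $L\cdot\gamma<\df(\gamma)/\epsilon$. Positive defects are bounded away from zero, so (1) follows.

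(2) Since $L$ is big and nef, $L+\eta D$ is $\QQ$-linearly equivalent to a big klt boundary for small $\eta$. By (1), $D\cdot\gamma\ge-C'\df(\gamma)$ on $\Gamma$ for some $C'$. So for $\eta<1/C'$ the divisor $K_X+L+\eta D$ is nonnegative on all free curves. It is pseudo-effective by Lemma \ref{mmp}(1), and effective by the nonvanishing theorem \cite[Theorem D]{BCHM}. In particular $D$ is nonnegative on $F$, and duality gives the last claim.
\end{proof}

\section{Free curves and homotopy classes}

Let $\theta\in\Gamma$ be nonzero and invariant. Let $\Gamma_\theta$ be the submonoid of elements orthogonal to every effective divisor that is orthogonal to $\theta$. Let $\Gamma_\theta[-\theta]$ be obtained from it by inverting $\theta$.

\begin{prop}\label{group}
There is a smooth locally closed subvariety $U\ni x$, containing the general member of every element of $\Gamma_\theta$, with the following properties.
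\begin{enumerate}
\item The homotopy class gives an isomorphism $\Gamma_\theta[-\theta]\cong\pi_2(U,x)$. In particular, every element of $\Gamma_\theta$ is a summand of a multiple of $\theta$.
\item Numerically equivalent invariant elements of $\Gamma_\theta$ differ by torsion in this group.
\item If only finitely many prime divisors are orthogonal to $\theta$, then $U$ is the complement of their union and of a closed set of codimension at least two.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: construction of $U$.} We form the rational quotient, as in \cite[IV.4]{Kol}. The closure of the locus swept out by $m\theta$ is irreducible and increases with $m$. So it equals a fixed subvariety $Y(x)$ for large $m$. As $\theta$ is invariant, $Y(x)$ is defined over $k_0(x)$, and we get a rational map $\pi:y\mapsto Y(y)$ to the Hilbert scheme. If $y$ is a generic point of $X$ lying on a curve of $m\theta$, attaching curves at $y$ shows that $Y(y)\subset Y(x)$, so the two are equal. Hence $Y(x)$ is the closure of the fiber of $\pi$ through $x$, and the general member of $A=m\theta$ is very free in this fiber.

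Consider the members of the dominant component of $A$ which lie in the smooth locus of $\pi$ and are very free in a fiber. They cover an open set $\mathcal U\subset X$. Let $U$ be the fiber of $\pi|_{\mathcal U}$ through $x$, and let $P$ be the family of those members $g_t$ which lie in $U$. The map $\ev_0:P\to U$ is smooth and surjective. It is a fiber bundle with connected fibers outside a proper closed subset $Z\not\ni x$. The map $(\ev_0,\ev_\mu)$ is smooth for $\mu\ne0$.

The divisors in $X\setminus\mathcal U$ and the linear system defining $\pi$ are orthogonal to $\theta$. So the general member of any element of $\Gamma_\theta$ lies in $U$. Conversely, $U$ misses every effective divisor $D\not\ni x$ orthogonal to $\theta$, since a very free curve meeting $D$ can be deformed to meet it properly. Every effective numerical class has a representative over $k_0$, which avoids $x$. So every based rational curve in $U$ defines an element of $\Gamma_\theta$. These remarks also prove (3).

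\emph{Step 2: chains.} A \emph{chain} consists of maps $f_0,f_\infty$ to $U$, holomorphic near $|z|\le1$ and $|z|\ge1$ respectively, with $f_0(0)=x$, and of $k\ge1$ pairs of loops $t_i,t_i':S^1\to P$ satisfying
\[
\ev_0t_1=f_0,\qquad\ev_1t_i=\ev_1t_i',\qquad\ev_0t_i'=\ev_0t_{i+1},\qquad\ev_0t_k'=f_\infty.
\]
Suppose first that the loops are holomorphic near $S^1$. Assign to $t_1,t_1',\dots,t_k'$ disjoint concentric annuli close to $S^1$, of increasing radii. On an annulus with central radius $\rho$ put $\zeta=(z/\rho)^p$. We look for a morphism $G:\PP^1\to U$ with $G(0)=x$ which has the form
\begin{equation}\label{layers}
g_{t(z)}\Bigl(\frac{\mu\zeta}{1+\zeta}\Bigr)\qquad\text{and}\qquad g_{t'(z)}\Bigl(\frac{\mu}{1+\zeta}\Bigr)
\end{equation}
on the two annuli of each pair, with $\mu=1$. On the other pieces the unknown is $G$ itself.

As $p\to\infty$, the arguments in \eqref{layers} tend to $0$ or $\mu$ on the boundary circles, and the chain solves the limit problem. This solution is regular. Indeed, $(\ev_0,\ev_\mu)$ is a submersion, so the two evaluations on each annulus can be varied independently. The linearized problem thus splits into Cousin problems on proper subdomains of $\PP^1$.

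Lemma \ref{ift} gives $G$ for large $p$. We define
\[
c_p=[G]-2kpA\in\Gamma_\theta[-\theta].
\]
All assertions about $c_p$ are meant for sufficiently large $p$. A solution restricts to a solution for thinner annuli, and the central radii enter only through the small parameter. So $c_p$ does not depend on the annuli. By Lemmas \ref{ift} and \ref{approx}, $c_p$ is defined for continuous chains and is constant in continuous families of chains.

Inserting a pair $(t,t)$ into a chain does not change $c_p$. To see this, let $\mu$ go from $1$ to $0$ for this pair. The limit solutions remain regular, since at $\mu=0$ the two annuli behave like pieces on which the unknown is $G$. As $\mu\to0$, the map $G$ converges to a solution for the shorter chain with $2p$ members of $P$ attached at the points $\zeta=-1$.

Suppose that $f_0,f_\infty$ are the two halves of a based morphism $f$ and that every pair has the form $(t,t)$. Then we can remove the last pair as well, because $H^1(f^*T_U(-1))=0$. In this case $c_p=[f]$.

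\emph{Step 3: cylinders.} Suppose that $f_0|_{S^1}$ and $f_\infty|_{S^1}$ are joined by a path of loops $u_\tau$ in $U$, each meeting $Z$ at only finitely many points of $S^1$. Each $u_\tau$ lifts to $P$: use local sections near those points, and the connectedness of the fibers elsewhere. Since $(\ev_0,\ev_1)$ is a submersion, on short intervals $[\tau,\tau']$ there are continuous lifts $t_\sigma$ of $u_\sigma$ with $\ev_1t_\sigma$ independent of $\sigma$. The pairs $(t_\tau,t_{\tau'})$ for a fine subdivision form a chain.

If $s_\sigma$ is another system of lifts on $[\tau,\tau']$, consider the two consecutive pairs $(t_\tau,t_\sigma),(s_\sigma,s_{\tau'})$ and move $\sigma$ from $\tau$ to $\tau'$. By Step 2 this shows that $c_p$ is independent of the lifts and of the subdivision. The lifts also exist locally in families. So $c_p$ is constant in continuous families of data $(f_0,u_\tau,f_\infty)$.

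Call a continuous based map $u:\PP^1\to U$ \emph{admissible} if it is real-analytic on every circle $|z|=\tau$ and $u([0,\infty])$ misses $Z$. Every based map is homotopic to an admissible one, and homotopic admissible maps are homotopic through admissible maps. Indeed, the second condition can be arranged because the arc $[0,\infty]$ contracts to the base point. The first is obtained by Poisson smoothing along the circles in a real-analytic embedding of $U$, followed by retraction to $U$.

An admissible $u$ gives data as above, with constant discs and $u_\tau(z)=u(\tau z)$. So $c_p(u)$ is defined, and it depends only on the class of $u$ in $\pi_2(U,x)$.

A based morphism $f$ is admissible after reparametrization. The discs $f(\rho z)$ and $f(z/\rho)$, joined by the loops $f(\tau z)$ for $\rho\le\tau\le1/\rho$, form a family of data over $0\le\rho\le1$. By Step 2, $c_p(f)=[f]$. This proves injectivity in (1).

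Each annulus in \eqref{layers} wraps $p$ times around a member of $P$, and the class of $A$ is fixed by $\pi_1(U)$ because $\ev_0$ has connected general fibers. If we replace each argument in \eqref{layers} by a radial parametrization of $[0,1]$, we obtain a sphere homotopic to $u$. So $G$ has homotopy class $[u]+2kp[A]$, and $c_p(u)$ has class $[u]$. This proves surjectivity.

\emph{Step 4: proof of (2).} Let $\delta,\delta'$ be invariant and numerically equivalent. Resolve $\pi$ and let $Y\supset U$ be the smooth projective fiber through $x$. Every numerical divisor class on $Y$ has a representative over a finite extension of $k_0(\pi(x))$. The sum of its $\cG$-conjugates extends to the total space. Since $\delta$ and $\delta'$ are invariant and their general members miss the exceptional divisors, they are numerically equivalent on $Y$. So they agree in $H_2(Y,\QQ)$.

The kernel of $H_2(U,\QQ)\to H_2(Y,\QQ)$ has weights less than $-2$, while classes of complete curves span a substructure of pure weight $-2$ \cite{Del}. Hence $\delta$ and $\delta'$ agree in $H_2(U,\QQ)$.

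The curves of $P$ through $x$ give a dominant map to $U$ which is trivial on $\pi_1$, so $\pi_1(U)$ is finite. Therefore $(\pi_2(U)\otimes\QQ)^{\pi_1(U)}=H_2(U,\QQ)$. The classes of $\delta$ and $\delta'$ are fixed by $\pi_1(U)$ for the same reason as that of $A$. So they differ by torsion.
\end{proof}

\section{Number of components}

The group $\cG$ acts on the finitely generated monoid $\Gamma_F$ through a finite quotient, of order $N$ say. Let $\Tr\delta$ be the sum of the $N$ translates of $\delta$.

Write $\Gamma_F$ as a quotient of $\NN^s$. Congruences on $\NN^s$ are semilinear sets. Semilinear sets are closed under first-order definitions, and each is a finite disjoint union of translates of free submonoids \cite{ES,GS}. Represent each orbit by its lexicographically least preimage in $\NN^s$. We find that each of $\cS$ and $\cP$ has a set of representatives which is a finite disjoint union of \emph{cells}
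\begin{equation}\label{cell}
\{\gamma_0+n_1\delta_1+\dots+n_j\delta_j:\ n_i\in\NN\}\subset\Gamma_F,
\end{equation}
in which different tuples $(n_i)$ give different elements. A cell with $j\ge1$ has $O(\ell^{j-1})$ elements of degree $\ell$.

\begin{lemm}\label{lift}
For each cell there is an $a$-cover $f:Y\to X$ such that the $\delta_i$ lift to curves with linearly independent classes in $F(Y,L)$.
\end{lemm}

\begin{proof}
We may assume that $j\ge1$. Let $\Psi$ be the monoid of summands of multiples of $\sum\delta_i$, and let $\Psi_\QQ$ be its group completion tensored with $\QQ$. The $\delta_i$ are linearly independent in $\Psi_\QQ$, because a relation would identify two elements of the cell. Choose $\gamma=\sum n_i\delta_i$ with $(n_i)$ positive and outside finitely many hyperplanes, so that every element of $\cG$ fixing $\gamma$ fixes each $\delta_i$ in $\Psi_\QQ$.

Let $f:Y\to X$ be a smooth model of the Stein factorization of the evaluation map of the dominant component of $\gamma$. Then $\gamma$ determines a point $x'$ over $x$, and lifts to an invariant element $\gamma'$ of the monoid of $(Y,x')$. The two families have the same dimension, so $(K_Y+L)\cdot\gamma'=0$. Thus $f$ is an $a$-cover, as in \cite[Proposition 5.15]{LT19}.

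A general broken curve realizing $\gamma=\sum n_i\delta_i$ lies in the open set over which $f$ is finite. Taking a limit of lifts, we see that it lifts with the same domain. So $\delta_i$ lifts to a summand $\delta_i'$ of $\gamma'$.

A numerical relation among the $\delta_i'$ is also one among their traces on $Y$. By Proposition \ref{group}(2) for $\gamma'$, a multiple of it holds after inverting $\gamma'$. The Galois group for $(Y,x')$ fixes $\gamma$, so the trace of $\delta_i'$ maps to a fixed positive multiple of $\delta_i$ in $\Psi_\QQ$. Hence the relation is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Part (4) follows from \eqref{cell}.

We first prove the lower bounds. Let $f:Y\to X$ be an $a$-cover. A dominant component on $Y$ with class in $F(Y,L)$ is orthogonal to the ramification divisor. By dimension it dominates a member of $\cS$, and at most $\deg f$ components have the same image. By Corollary \ref{fg} for $Y$, the cone $F(Y,L)$ is rational polyhedral and is generated by classes of free curves. Taking sums, we find $\gg\ell^{b(Y,L)-1}$ members of $\cS$ of each sufficiently divisible degree $\ell$. Since $\Gamma_F$ has polynomial growth, $B$ is finite, and we get the lower bound in (2). Taking sums of curves which represent a common multiple of the vertices of $F(Y,L)\cap f_*^{-1}(\alpha)$ gives the lower bound in (3).

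By Lemma \ref{lift} every cell has $j\le B$. So $\Gamma_F$ has $O((\ell+1)^{B-1})$ elements of degree $\ell$. For defect $k$, the number of possible $\gamma_0$ in Corollary \ref{fg}(1) is $e^{O(k+1)}$ by \eqref{bezout}. This proves (1). A dominant component of degree $\ell$ and defect $k$ has dimension $\ell-k+n$. Summing over $k$ gives the upper bound in (2) for $q>C$.

For (3), consider a cell which meets the class $m\alpha$ for infinitely many $m$. The polytope $Q=\{(n_i)\in\mathbb R_{\ge0}^j:\sum n_i[\delta_i]=\alpha\}$ is then nonempty, and $\dim Q\le e(\alpha)$ by Lemma \ref{lift}. The tuples of class $m\alpha$ satisfy the linear conditions defining $mQ$ up to a bounded error. So they lie within a bounded distance of $mQ$, and there are $O(m^{\dim Q})$ of them.
\end{proof}

\section{Geometric Manin's Conjecture}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Consider a cell \eqref{cell} of $\cP$ with $j\ge1$. Both $\gamma_0$ and $\gamma_0+\delta_i$ are invariant, so $\gamma_0+\delta_i=\gamma_0+\sigma\delta_i$ for all $\sigma\in\cG$. Applying this repeatedly,
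\begin{equation}\label{trace}
\gamma_0+N\sum n_i\delta_i=\gamma_0+\sum n_i\Tr\delta_i.
\end{equation}
Suppose that the classes $[\delta_i]$ are linearly dependent. Proposition \ref{group}(2) for $\theta=\sum\Tr\delta_i$ then gives two distinct tuples with the same right side in \eqref{trace}. This contradicts the definition of a cell. So $j\le b$, and each cell has at most one element in each numerical class.

(2) Let $\theta\in\Gamma_F$ be invariant with class in the relative interior of $F$. By Corollary \ref{fg}, the trace of the sum of the generators is such an element. We have $\Gamma_F\subset\Gamma_\theta$, and Proposition \ref{group}(1) gives equality. So the group completion $\Pi$ of $\Gamma_F$ is $\Gamma_F[-\theta]=\pi_2(U,x)$. Put $\Lambda=\Pi^{\cG}$. By Proposition \ref{group}(2), applied to traces, $\Lambda\otimes\mathbb R$ maps isomorphically to the span of $F$.

The congruences ``$\delta+k\theta=\delta'+k\theta$'' on $\Gamma_F$ increase with $k$. They stabilize because $\ZZ[\Gamma_F]$ is Noetherian. So for large $k$ the $\cG$-stable set $I=k\theta+\Gamma_F$ injects into $\Pi$, and its invariant elements are identified with $I\cap\Lambda$.

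A finitely generated submonoid which generates $\Pi$ contains all elements of $\Pi$ lying over a translate of its real cone. The invariant part of the cone of $\Gamma_F$ maps onto $F$. So $I\cap\Lambda$ contains every $\lambda\in\Lambda$ whose class lies in a suitable translate of $F$. This accounts for all but $O(\ell^{b-2})$ of the $\lambda$ of degree $\ell$ with $[\lambda]\in F$.

Likewise, all but $O(\ell^{b-2})$ primitive components of degree $\ell$ lie in $I$. Indeed, cells with $j<b$ are negligible. If $j=b$, the class of $\sum\Tr\delta_i$ is in the relative interior of $F$. By Proposition \ref{group}(1), a multiple of this element lies in $I$. By \eqref{trace}, so does every element of the cell with all $n_i$ large. Summing over $\ell\le d$ with weight $q^{\ell+n}$ proves (2).

(3) The components of $E$ are orthogonal to $F$. Conversely, let $D$ be a prime divisor orthogonal to $F$. Corollary \ref{fg}(2), applied to $-D$, shows that $D\subset E$. By Proposition \ref{group}(3), $U$ differs from $X\setminus E$ in codimension at least two, so they have the same $\pi_1$ and $\pi_2$. The $\cG$-orbit of $\delta\in\Gamma_F$ is the set of components of a general fiber of an evaluation map, so it is a monodromy orbit. Its image in $\Pi$ is therefore the $\pi_1(U)$-orbit of the class of $\delta$. This identifies $\Lambda$.

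Every primitive component is a Manin component, and every Manin component $M$ lies in $\cS$. Let $Y\to X$ be a smooth model of the Stein factorization of the evaluation map of $M$. It is an $a$-cover, and $M$ comes from a primitive component on $Y$. Since $\cG$ acts through a finite group, only finitely many $Y$ occur up to birational equivalence. An $a$-cover with $b(Y,L)>b$ is face contracting, and is excluded by \cite[Definition 6.2]{LT19}. So (2), applied to each $Y$, gives the upper bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
Here $E$ is empty and $X$ is simply connected, so $\Lambda=H_2(X,\ZZ)$. This group surjects onto $N_1(X)_\ZZ$, and the kernel is its torsion subgroup. Since $H^2(X,\mathcal O_X)=0$, the kernel has order $|\Br(X)|$. The number of nef integral classes of degree $ir$ is asymptotic to $\alpha(X,L)i^{\rho(X)-1}$. Now apply Theorem \ref{main}(2).
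\end{proof}

The definition of a Manin component in \cite{LT19} keeps the families coming from $a$-covers with $\kappa(K_Y+L)=0$ for which $F(Y,L)\to F(X,L)$ is injective. Such families can change the leading constant. The following example is modeled on the fact that reducible algebras form a positive proportion of the cubic \'etale algebras over $\QQ$.

\begin{exam}\label{example}
Let $R$ be the two-dimensional irreducible representation of $S_3$. Let $Z\subset\PP(R^2\oplus\CC^{21})$ be the intersection of four general invariant sextics. It is a smooth Fano variety of Picard rank one, and it misses $\PP(R^2)$. So $Z$ lies in a vector bundle over $\PP^{20}$ whose fiber $R^2$ is the space of triples of points of $\CC^2$ with sum zero.

The fiberwise Hilbert--Chow morphism gives a crepant resolution $X\to Z/S_3$. Blowing up the transversal $A_1$ singularity gives a crepant resolution $Y\to Z/S_2$. Each has one exceptional divisor, $E_X$ and $E_Y$ respectively. So $X$ and $Y$ are weak Fano varieties of Picard rank two.

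The degree three map $Y\dashrightarrow X$ pulls back the basis $-K_X,E_X$ to the basis $-K_Y,E_Y$, and both anticanonical divisors are pulled back from $Z/S_3$. A resolution of this map is therefore an $a$-cover for $L=-K_X$ with adjoint Iitaka dimension zero and $b=2$, and it is not face contracting.

The monodromy around $E_X$ is a transposition, so a general free curve meeting $E_X$ has at most one lift to $Y$. Hence distinct primitive components on $Y$ with positive $E_Y$-degree give distinct components on $X$, each with Stein factorization birational to $Y$. There is no intermediate cover, so these are Manin components. They are not primitive.

By Theorem \ref{main} for $Y$, they contribute $\asymp q^dd$ to the counting function, in addition to the contribution in Corollary \ref{fano}. Thus Conjectures 6.5 and 6.6 of \cite{LT19} fail for $X$, even after inserting the factor $|\Br(X)|$.
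\end{exam}

\begin{thebibliography}{BCHM}

\bibitem[BLRT]{BLRT} R. Beheshti, B. Lehmann, E. Riedl, S. Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, arXiv:2010.06795.

\bibitem[Bir]{Bir} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BJ]{BJ} A. Burke, E. Jovinelly, \emph{Geometric Manin's Conjecture for Fano 3-folds}, arXiv:2209.05517.

\bibitem[Cam]{Cam} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).

\bibitem[Del]{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DGX]{DGX} Y.-H. Du, B. Guo, S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

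\bibitem[ES]{ES} S. Eilenberg, M. P. Sch\"utzenberger, \emph{Rational sets in commutative monoids}, J. Algebra 13 (1969).

\bibitem[For]{For} F. Forstneri\v c, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).

\bibitem[GS]{GS} S. Ginsburg, E. Spanier, \emph{Semigroups, Presburger formulas, and languages}, Pacific J. Math. 16 (1966).

\bibitem[Gou]{Gou} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. 22 (2012).

\bibitem[HW]{HW} W. Hu, P. Wu, \emph{One-cycles on rationally connected varieties}, arXiv:2612.01264.

\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann, E. Riedl, \emph{Finding large families of rational curves through Bend-and-Break}, arXiv:2608.27696.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LT19]{LT19} B. Lehmann, S. Tanimoto, \emph{Geometric Manin's Conjecture and rational curves}, Compos. Math. 155 (2019).

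\bibitem[Pol]{Pol} E. Poletsky, \emph{Holomorphic currents}, Indiana Univ. Math. J. 42 (1993).

\bibitem[Stab]{Stab} \emph{Stability for holomorphic spheres in rationally connected varieties}, arXiv:2612.51002.

\bibitem[Tan]{Tan21} S. Tanimoto, \emph{An introduction to Geometric Manin's conjecture}, arXiv:2110.06660.

\bibitem[TX]{TX} Z. Tian, Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem[Xu]{Xu} Z. Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\end{thebibliography}

\end{document}
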